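# Outliers of sparse random matrix sums: Locations, semilocalization and the exact entropy threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Hermitian $N\times N$ matrix $X=A+\sum_iZ_i$, where $A$ is deterministic and the $Z_i$ are independent and centered, with Hilbert–Schmidt norms $O(1/\sqrt{\log N})$ and polynomially small covariance. This includes the critical sparsity at which Gaussian universality fails. No graph structure, independence of entries or homogeneity is assumed. We show that the outliers of $X$ match, with multiplicity, the zeros of $\det(E-A-\sum_iZ_iG(E)Z_i)$, where $G$ solves the matrix Dyson equation, and that their eigenvectors are semilocalized. We then determine the number of outliers by a deterministic entropy formula. This yields a tail bound of matrix Chernoff type for the whole spectrum, with the exact exponent. As an application, we find the exact worst-case distortion of Bernoulli subspace embeddings at logarithmic sparsity.

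The proofs have two main inputs: (1) a Stein identity in operator norm, obtained by resampling a small fraction of the summands; (2) a construction of orthonormal bases adapted to the outliers, based on the Kadison–Singer paving theorem.

## 1 Introduction

Extreme eigenvalues of sparse random matrices govern spectral algorithms and randomized sketches. When the number $d$ of nonzero entries per row is a large power of $\log N$, they are understood in great generality: the spectrum is close to that of a deterministic free model [4, 8]. At $d\asymp\log N$ this description fails. In the Erdős–Rényi graph, vertices of high degree create outliers below the threshold $d=\log N/\log(4/e)$ [1, 17], and their eigenvectors are semilocalized [2]. Dumitriu, Wang, Wang and Zhu [10] and Dumitriu and Wang [9] obtained the corresponding picture at both Marčenko–Pastur edges of the bipartite graph.

These results treat one ensemble at a time, and they leave two general questions.

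1. What creates outliers in a sum of independent matrices that has no vertices and no degrees?
2. When do such outliers appear, and how many are there?

There are two obstacles. First, the existing proofs build vectors on tree-like balls and exclude further outliers by counting walks. Adding a non-diagonal deterministic matrix, or compressing to a subspace, destroys this structure. Second, the known thresholds come from a first moment over $N$ vertices, whereas a general matrix has a continuum of directions in which an outlier may form.

This paper answers both questions.

1. *Locations and eigenvectors.* The map $B\mapsto\sum_iZ_iBZ_i$ replaces the degree sequence and accounts for all outliers (Theorems 1.2 and 1.3).
2. *Transition boundaries.* The first moment is exact when taken in the best orthonormal basis (Theorem 1.4 and Corollary 1.5).
3. *Subspace embeddings.* The spectral boundaries of [9] are the worst case over all subspaces (Theorem 1.6).

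### 1.1 The model

Let $X=A+W$ and $W=\sum_iZ_i$. Here $A$ is a deterministic Hermitian $N\times N$ matrix, and $\mathbf Z=(Z_i)$ is a finite family of independent centered Hermitian matrices. Write $\ell=\log N$.

**Assumption 1.1.** For a constant $L\ge1$, almost surely, and for all $i$ and all matrices $B$,
$$
\Big\|\sum_i\mathbb EZ_i^2\Big\|\le L,\quad \|Z_i\|_{\rm HS}^2\le\frac L\ell,\quad \sum_i\mathbb E|\operatorname{tr}Z_iB|^2\le N^{-1/L}\|B\|_{\rm HS}^2,\quad \|A\|\le\ell^L. \tag{1.1}
$$

This assumption is in force throughout. For a graph with edge weights of order $d^{-1/2}$, the second condition says $d\gtrsim\log N$, and the third holds when edge probabilities are polynomially small. Define
$$
\mathcal D(B)=\sum_iZ_iBZ_i,\qquad \mathcal S(B)=\mathbb E\,\mathcal D(B),\qquad \Delta(B)=\mathcal D(B)-\mathcal S(B).
$$
When $B$ is random, $\mathcal S(B)$ means the deterministic linear map $\mathcal S$ applied to $B$.

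Choose Hermitian $A_k$ with $\sum_kA_k\otimes A_k=\sum_i\mathbb EZ_i\otimes Z_i$. Let $s_k$ be free semicircular operators on the full Fock space $\mathcal F$ with vacuum $\Omega$, and put $\iota u=u\otimes\Omega$. The free model is $X_{\rm free}=A\otimes1+\sum_kA_k\otimes s_k$, and $\Sigma$ denotes its spectrum. The function $G(z)=\iota^*(z-X_{\rm free})^{-1}\iota$ is analytic off $\Sigma$ and solves the matrix Dyson equation [11]
$$
G(z)^{-1}=z-A-\mathcal S(G(z)). \tag{1.2}
$$
Replacing $\mathcal S$ by $\mathcal D$ gives the *outlier matrix*
$$
M(z)=z-A-\mathcal D(G(z))=G(z)^{-1}-\Delta(G(z)).
$$
For real $E\notin\Sigma$ it is Hermitian, and $M'(E)\succeq1$ because $G'(E)\preceq0$.

### 1.2 Outlier locations and semilocalization

For $0<\kappa\le1$, let $\mathcal U_\kappa=\{E\in\mathbb R:\operatorname{dist}(E,\Sigma)\ge\kappa\}$. Write $J^\epsilon=J+[-\epsilon,\epsilon]$. Let $\mathsf N_X(J)$ count the eigenvalues of $X$ in $J$, and let $\mathsf N_M(J)=\sum_{E\in J}\dim\ker M(E)$.

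**Theorem 1.2 (Locations of outliers).** Fix $\kappa,\nu>0$ and $0<\epsilon<\kappa/2$. For large $N$, with probability at least $1-N^{-\nu}$, every set $J\subset\mathcal U_\kappa$ satisfies
$$
\mathsf N_X(J)\le\mathsf N_M(J^\epsilon),\qquad \mathsf N_M(J)\le\mathsf N_X(J^\epsilon).
$$

**Theorem 1.3 (Semilocalization).** There is $c=c(L,\kappa,\nu)>0$ such that, for every fixed $\epsilon>0$ and large $N$, the following holds with probability at least $1-N^{-\nu}$. Every normalized eigenpair $(\lambda,\psi)$ of $X$ with $\lambda\in\mathcal U_\kappa$ satisfies
$$
\|\mathbf 1_{[-\epsilon,\epsilon]}(M(\lambda))\,\psi\|\ge c .
$$

For the centered Erdős–Rényi graph, $G=g\cdot1$ and $M(E)=\operatorname{diag}(E-g(E)\alpha_x)$, where $\alpha_x=\sum_yW_{xy}^2$. Up to $o(1)$, the zeros are the values $\pm\alpha_x/\sqrt{\alpha_x-1}$, $\alpha_x>2$, found in [1], and Theorem 1.3 places mass on the resonant vertices. In general $M(E)$ is not diagonal in any deterministic basis.

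*Remark.* The third condition in (1.1) cannot be dropped; compare [3]. Let $X$ be block diagonal, with independent symmetric $d\times d$ blocks of random signs divided by $\sqrt d$, where $d\sim\ell/5$. Then $\Sigma=[-2,2]$ and $M$ has no zeros. Yet with high probability some block has a positive principal submatrix of size $\lfloor\sqrt\ell\rfloor$, so $\|X\|\ge\sqrt5-o(1)$.

### 1.3 Transition boundaries

A *tilt* is a product law $\mathbb Q$ for $\mathbf Z$, and $H(\mathbb Q)$ is its relative entropy with respect to the true law. For a unit vector $u$, define
$$
\mathcal I_\epsilon(E,u)=\inf\{H(\mathbb Q):\|\mathbb E_{\mathbb Q}M(E)u\|\le\epsilon\},\qquad
\mathcal N_\epsilon(E)=\sup_{(u_j)}\sum_{j=1}^Ne^{-\mathcal I_\epsilon(E,u_j)},
$$
where the supremum is over orthonormal bases. The function $G$ is always that of the true law. Thus $\mathcal I_\epsilon$ is the Cramér rate of a sum of independent vectors, and $\mathcal N_\epsilon$ is deterministic.

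**Theorem 1.4 (Outlier counts).** There is $C=C(L,\kappa,\nu)$ such that the following hold for fixed $0<\epsilon<1/C$ and $\delta>0$, large $N$, all $E\in\mathcal U_\kappa$, and $J=[E-\epsilon,E+\epsilon]$.

(i) We have
$$
\ell^{-1}\mathcal N_{\epsilon/16}(E)-N^{-\nu}\le\mathbb E\,\mathsf N_X(J)\le\ell^{C}\mathcal N_{C\epsilon}(E)+N^{-\nu}.
$$

(ii) If $\mathcal N_{\epsilon/16}(E)\ge N^\delta$, then $\mathsf N_X(J)\ge\ell^{-1}\mathcal N_{\epsilon/16}(E)$ with probability at least $1-N^{-\delta/3}$.

Suppose that $\rho(E)=\lim_{\epsilon\to0}\lim_N\ell^{-1}\log\mathcal N_\epsilon(E)$ exists. Then, with high probability, there are no outliers near $E$ if $\rho(E)<0$, and their number has exponent $\rho(E)$ if $\rho(E)>0$.

Let $\mathcal E_h$ be the set of $E\notin\Sigma$ at which $\mathbb E_{\mathbb Q}M(E)$ is singular for some tilt with $H(\mathbb Q)\le h$.

**Corollary 1.5 (Tail bound with exact exponent).** Fix $K\ge1$ and $0<\epsilon<1$. There are $c,C>0$ such that, for large $N$ and $0\le h\le K\ell$,
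$$
\mathbb P\big(\operatorname{Spec}X\not\subset(\Sigma\cup\mathcal E_h)^\epsilon\big)\le N\ell^Ce^{-h},
$$
while $\mathbb P(\operatorname{dist}(E,\operatorname{Spec}X)\le\epsilon)\ge ce^{-h}$ for every $E\in\mathcal E_h\cap\mathcal U_\epsilon$.

### 1.4 Sparse subspace embeddings

Let $n/m\to\vartheta^4>1$, $N=n+m$, $d=b\log N$ with $b>0$ fixed, and $p=d/\sqrt{mn}$. Let $S$ be an $n\times m'$ matrix with i.i.d. entries distributed as $(\xi-p)/\sqrt d$ or as $\pm\xi/\sqrt d$, where $\xi\sim\operatorname{Ber}(p)$ and the sign is uniform. Define
$$
[a_-,a_+]=\{a\ge0:a\log(a/\vartheta^2)-a+\vartheta^2\le1/b\},\qquad \Lambda(a)=\sqrt{a+\vartheta^{-2}+\frac1{a-\vartheta^2}},
$$
and set $\lambda_-=\Lambda(a_-\wedge(\vartheta^2-1))$ and $\lambda_+=\Lambda(a_+\vee(\vartheta^2+1))$. These are the spectral boundaries of [9].

**Theorem 1.6 (Worst-case distortion).** Fix $\epsilon>0$. Uniformly over $m'\ge m$ and deterministic $U\in\mathbb C^{m'\times m}$ with $U^*U=1$, with probability tending to one,
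$$
\lambda_--\epsilon\le s_{\min}(SU)\le s_{\max}(SU)\le\lambda_++\epsilon .
$$
For $U=1$, the two extreme singular values converge in probability to $\lambda_-$ and $\lambda_+$.

Put $\eta=\vartheta^{-2}$. The sketch therefore attains the Gaussian distortion $1\pm\eta$ on each subspace exactly when its mean number of nonzero positions per column is at least
$$
\frac{(1+o(1))\log m}{(1+\eta)\log(1+\eta)-\eta}.
$$

### 1.5 Related literature

**Degree-induced outliers.** The closest works are [1, 2, 9, 10, 17], which treat homogeneous matrices with independent entries; see [6] for $d\gg\log N$. Several of them give error rates and reach $d\ll\log N$. The present results give no rate and do not cover that range. For graphs, $M$ corresponds to the single defect approximation of Biroli and Monasson [7].

**Matrix concentration.** Gaussian matrices are compared with $X_{\rm free}$ in [4, 5, 11]. Brailovskaya and van Handel [8] extend this to independent sums when $\max_i\|Z_i\|\ll\ell^{-2}$, that is, $d\gg\ell^4$. Tropp gives one-sided Gaussian comparisons [19] and a proof of universality by exchangeable pairs [20]. These comparisons with Gaussian models do not locate the outliers present at criticality. The resampling used below is an exchangeable pair in the sense of Stein.

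**Sparse embeddings.** The optimal order of sparsity, conjectured by Nelson and Nguyen [14], was obtained by Heidary [12]; see also [16]. Theorem 1.6 gives the exact limit for the i.i.d. model.

### 1.6 Notation

The operator and trace norms are $\|\cdot\|$ and $\|\cdot\|_1$, and $R(z)=(z-X)^{-1}$. For a random matrix $F$ and $\nu\ge1$, put $\|F\|_{(\nu)}=(\mathbb E\|F\|^{\nu\ell})^{1/(\nu\ell)}$.

For $a\ge0$ independent of $N$, we write $F=\mathcal O(a)$ if $\limsup_N\|F\|_{(\nu)}\le C_\nu a$ for every $\nu$, with $C_\nu$ independent of the parameters displayed in $a$. We write $F\approx F'$ if $F-F'=\mathcal O(0)$. These relations respect products and conditional expectations. By Markov's inequality, $F=\mathcal O(a)$ with $a>0$ gives $\|F\|\le3C_\nu a$ with probability at least $1-N^{-\nu}$ for large $N$.

All deterministic data, including $E$, may depend on $N$, so the estimates are uniform in them. For a Hermitian family $\mathbf Y=(Y_k)$, put
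$$
\sigma(\mathbf Y)^2=\Big\|\sum_kY_k^2\Big\|,\qquad v(\mathbf Y)^2=\sup_{\|B\|_{\rm HS}=1}\sum_k|\operatorname{tr}Y_kB|^2=\|(\operatorname{tr}Y_kY_l)_{k,l}\|.
$$
Finally, $\Xi=1+\sigma(\mathbf Z)^2+\ell\,v(\mathbf Z)^2$.

### 1.7 Organization

Section 2 establishes the Stein identity. Section 3 proves Theorems 1.2 and 1.3, and Section 4 proves the remaining results. Appendices A and B contain deferred proofs, and Appendix C states the quoted inequalities.

## 2 Resampling in Operator Norm

### 2.1 Proof strategy

Call $P$ *thin* if $\mathcal S(P^*P)\approx0$. Both $\Delta(B)$ and the spectral projection onto the outliers are thin, and an independent copy of $W$ is negligible between two thin matrices. To apply this to $W$ itself, we resample a fraction $q$ of the summands and expand to first order in $q$. The expansion works in operator norm because the resampled part has norm $\mathcal O((\log1/q)^{-1/2})$.

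### 2.2 Main estimates

The three lemmas of this subsection are proved in Appendix A.

**Lemma 2.1 (Norm bound).** We have $\Xi=\mathcal O(1)$. Let $Y_i$ be independent centered matrices, not necessarily Hermitian, satisfying the second and third bounds in (1.1). Put $s^2=\|\sum_i\mathbb EY_iY_i^*\|\vee\|\sum_i\mathbb EY_i^*Y_i\|$. For every integer $k\ge2$ and $N\ge N_0(k,L)$,
$$
\Big\|\sum_iY_i\Big\|_{(\nu)}\le C_{L,\nu}\frac{1+s\sqrt k}{\sqrt{\log k}} .
$$
In particular, $W=\mathcal O(1)$.

Fix $0<q\le1/2$ and put $r_q=(\log1/q)^{-1/2}$. Let $\mathbf Z'$ be an independent copy of $\mathbf Z$, and let $I$ contain each index independently with probability $q$. Let $\widetilde{\mathbf Z}$ be $\mathbf Z$ with $Z_i$ replaced by $Z_i'$ for $i\in I$. It has the law of $\mathbf Z$ and is independent of $(I,(Z_i)_{i\in I})$.

A tilde denotes evaluation at $\widetilde{\mathbf Z}$, and $\mathbb E'=\mathbb E[\,\cdot\,|\mathbf Z]$. We write $W_I,\mathcal D_I$ for the sums restricted to $I$, and $W_I',\mathcal D_I'$ for the same sums formed from $\mathbf Z'$. Call $P$ *small* if $P=\mathcal O(r_q)$ and $\mathbb E'(PP^*+P^*P)=\mathcal O(q)$.

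**Lemma 2.2.** (a) Suppose $P,Q=\mathcal O(1)$, $T=\mathcal O(a)$, and $\mathbb E'PP^*,\ \mathbb E'Q^*Q=\mathcal O(q)$, where the matrices may be rectangular. Then $\mathbb E'PTQ=\mathcal O(qa)$.

(b) For bounded deterministic $B$, the matrices $W_I$, $W_I'$, $r_q^{-1}\mathcal D_I(B)$ and $r_q^{-1}\mathcal D_I'(B)$ are small.

A *word* is a product of a fixed number of factors of the forms
$$
B,\qquad\mathcal D(B),\qquad R(z),\qquad(B'-\mathcal D(B))^{-1}.
$$
Here $B,B'$ are deterministic, and $\|B\|$, $|\operatorname{Im}z|^{-1}$ and the norm of the last inverse are bounded uniformly in $N$ and the sample. An *observable* is a finite sum of words, and is $\mathcal O(1)$. For example, $M(z)^{-1}$ is a word, since $\operatorname{Im}M(z)\succeq\operatorname{Im}z$ in the upper half-plane.

An *increment* $\delta$ is either $W-\widetilde W$ or $\mathcal D(B)-\widetilde{\mathcal D}(B)$. Telescoping and the resolvent identity give, for any observable $F$ and any two samples,
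$$
F-\widetilde F=\sum U\delta\widetilde U'=\sum\widetilde U\delta U'=\sum U\delta U'+\sum U\delta\,\widetilde U''\delta'U'. \tag{2.1}
$$
Each sum has boundedly many terms, and $U,U',U''$ denote words. Let $\partial F[V]$ be the derivative defined by $\partial R[V]=RVR$ and the Leibniz rule, with all other factors held fixed. The terms $U\delta U'$ with $\delta=W-\widetilde W$ add up to $\partial F[W-\widetilde W]$.

**Lemma 2.3 (Weak law).** For observables $F,F'$:

(a) $\mathcal S(F)\approx\mathcal S(\mathbb EF)$ and $\mathcal D(F)\approx\mathcal D(\mathbb EF)$;

(b) $\|\mathbb E[F\Delta(B)F']\|\to0$;

(c) $\|\mathbb ER(z)-G(z)\|\to0$.

A *test function* is a translate of a fixed real function in $C_c^\infty$. The Helffer–Sjöstrand formula associates to it a complex measure $\mu_\varphi$, supported in any prescribed complex neighborhood of $\operatorname{supp}\varphi$, which integrates every power of $|\operatorname{Im}z|^{-1}$. For $f$ analytic in that neighborhood and $x\in\mathbb R$,
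$$
\int\frac{f(z)}{z-x}\,\mu_\varphi(dz)=\varphi(x)f(x),\qquad\int f\,d\mu_\varphi=0. \tag{2.2}
$$
All bounds in this section are polynomial in $|\operatorname{Im}z|^{-1}$. They may therefore be integrated against $\mu_\varphi$, by Minkowski's inequality and Fatou's lemma. We set $\partial\varphi(X)[V]=\int R(z)VR(z)\,\mu_\varphi(dz)$.

### 2.3 The Stein identity

**Proposition 2.4.** Let $P,Q$ be observables, or let $P=\varphi(X)B$ and $Q=\varphi(X)$ with $B$ deterministic and bounded. If $P$ and $Q^*$ are thin, then
$$
PWQ\approx\sum_i\big(\partial P[Z_i]\,Z_iQ+PZ_i\,\partial Q[Z_i]\big). \tag{2.3}
$$

*Proof.* Condition on $(I,\widetilde{\mathbf Z})$ and apply Lemma 2.1 to $\widetilde PZ_i\widetilde Q/(\|\widetilde P\|\|\widetilde Q\|)$, $i\in I$. This gives
$$
\|\widetilde PW_I\widetilde Q\|_{(\nu)}\le\frac{C_{L,\nu}}{\sqrt{\log k}}\Big\|\,\|P\|\|Q\|+\sqrt k\,\|P\|\|\mathcal S(QQ^*)\|^{1/2}+\sqrt k\,\|Q\|\|\mathcal S(P^*P)\|^{1/2}\Big\|_{(\nu)}.
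$$
Letting $N\to\infty$ and then $k\to\infty$ shows that $\widetilde PW_I\widetilde Q\approx0$ for each fixed $q$.

Let $\Phi$ be the left side of (2.3) minus the right side. We claim that, for arbitrary observables,
$$
\mathbb E'[\widetilde PW_I\widetilde Q]=q\Phi+\mathcal O(qr_q). \tag{2.4}
$$
Expand
$$
\widetilde PW_I\widetilde Q=PW_IQ-(P-\widetilde P)W_IQ-PW_I(Q-\widetilde Q)+(P-\widetilde P)W_I(Q-\widetilde Q).
$$
The first term has conditional mean $qPWQ$. By (2.1), the last is a sum of terms $U\delta T\delta'U'$ with $\delta,\delta'$ small and $T=\mathcal O(r_q)$. It contributes $\mathcal O(qr_q)$ by Lemma 2.2(a).

By (2.1) and Lemma 2.2(b), $P-\widetilde P$ equals $\partial P[W_I-W_I']$ plus terms $U\alpha T$ with $\alpha$ small and $T=\mathcal O(r_q)$. The latter again contribute $\mathcal O(qr_q)$. For the former, every word $U'$ satisfies
$$
\mathbb E'[(W_I-W_I')U'W_I]=q(1-q)\mathcal D(U')+q^2WU'W=q\sum_iZ_iU'Z_i+\mathcal O(q^2).
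$$
The third term is treated symmetrically, which proves (2.4).

Since (2.4) is bilinear, integration extends it to $P=\varphi(X)B$, $Q=\varphi(X)$. For thin $P,Q^*$ we obtain $\Phi=\mathcal O(r_q)$. As $\Phi$ does not depend on $q$, letting $q\to0$ finishes the proof. ∎

## 3 The Semilocalized Phase

### 3.1 Comparison operator

Put $Vu=(\iota Z_iu)_i$ and $X_\oplus=\bigoplus_iX_{\rm free}$. On $\mathbb C^N\oplus\bigoplus_i(\mathbb C^N\otimes\mathcal F)$ define
$$
\widehat X=\begin{pmatrix}A&V^*\\V&X_\oplus\end{pmatrix},
$$
and let $\pi$ be the projection onto $\mathbb C^N$. Note that $\|V\|=\sigma(\mathbf Z)$. Schur's formula gives $\pi(z-\widehat X)^{-1}\pi^*=M(z)^{-1}$. The spectrum of $\widehat X$ outside $\Sigma$ is discrete, and its counting function there is $\mathsf N_M$.

Let $\mathcal J$ be the class of products $U\Delta(B)U'$ in which the words $U,U'$ contain no factor $R(z)$.

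**Lemma 3.1.** For $\Theta,\Theta'\in\mathcal J$ and every test function $\varphi$,
$$
\Theta\,\varphi(X)\,\Theta'\approx\Theta\,\pi\varphi(\widehat X)\pi^*\,\Theta' .
$$

*Proof.* Fix a nonreal $z$ and take $P=\Theta M(z)^{-1}$ and $Q=R(z)\Theta'$. By Lemma 2.3(a) and (b), $P$ and $Q^*$ are thin. Since $\partial P=0$, Proposition 2.4 and Lemma 2.3(a), (c) give
$$
PWQ\approx P\,\mathcal D(R)\,Q\approx P\,\mathcal D(G)\,Q .
$$
The identity $R-M^{-1}=M^{-1}(W-\mathcal D(G))R$ turns this into $\Theta(R-M^{-1})\Theta'\approx0$. Now integrate against $\mu_\varphi$. ∎

### 3.2 Exclusion of further outliers

Lemma 3.1 describes the part of the spectrum that is visible through $\Delta$. The next result shows that every outlier is visible. Define the $2N\times N$ matrix
$$
\Theta_E=\begin{pmatrix}\Delta(G(E))\\ \Delta(G'(E))\end{pmatrix}.
$$

**Proposition 3.2.** There are $c,C,w_0>0$, depending on $L,\kappa,\nu$, such that for fixed $0<w\le w_0$, large $N$ and $E\in\mathcal U_\kappa$, the following hold with probability at least $1-N^{-\nu}$. For all unit vectors $\psi$ and $\widehat\psi$ in the spectral subspaces of $X$ and $\widehat X$ for $[E-w,E+w]$,
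$$
\|\Theta_E\psi\|\ge c,\qquad\|\Theta_E\pi\widehat\psi\|\ge c,\qquad\|M(E)\pi\widehat\psi\|\le Cw .
$$

*Proof.* Write $G,G',M$ for the values at $E$.

*The matrix $X$.* Take a test function $0\le\varphi\le1$ that equals one on $[E-w,E+w]$ and is supported in $[E-2w,E+2w]$. Choose the associated measures in the disc $|z-E|\le3w\le\kappa/2$, where $G(z)$ is analytic.

Let $B$ be deterministic and bounded, and put $P=\varphi(X)B$ and $Q=\varphi(X)$. By Lemma 2.3 and (2.2),
$$
\mathcal S(P^*P)\approx\int\mathcal S(B^*G(z)B)\,\mu_{\varphi^2}(dz)=0 .
$$
So $P$ and $Q$ are thin. Write $G(z)=\sum_kG_k(z-E)^k$, where $\|G_k\|\le\kappa^{-k-1}$. Then
$$
\begin{aligned}
\sum_i\partial P[Z_i]Z_i&=\int R(z)\,\mathcal D(R(z)B)\,\mu_\varphi(dz)\approx\int R(z)\,\mathcal D(G(z)B)\,\mu_\varphi(dz)\\
&=\sum_{k\ge0}\varphi(X)(X-E)^k\,\mathcal D(G_kB)=Q\,\mathcal D(GB)+\mathcal O(w).
\end{aligned}
$$
Similarly, $\sum_iZ_i\partial Q[Z_i]=\mathcal D(G)Q+\mathcal O(w)$. Also $WQ=(E-A)Q+\mathcal O(w)$. Proposition 2.4 therefore gives
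$$
Q\,[BM-\mathcal D(GB)]\,Q=\mathcal O(w).
$$

Differentiating (1.2) gives $G(1-\mathcal S(G'))G=-G'$. Choose $B=(1-\mathcal S(G'))G$. Then $GB=-G'$ and $BM=1-\mathcal S(G')-B\Delta(G)$, so
$$
Q\,\big[1-B\Delta(G)+\Delta(G')\big]\,Q=\mathcal O(w), \tag{3.1}
$$
with constants depending only on $L,\kappa,\nu$. Since $Q\psi=\psi$, testing (3.1) on $\psi$ gives $1\le C\|\Theta_E\psi\|+Cw$.

*The operator $\widehat X$.* Write $\widehat\psi=(u,y)$ and $(E-\widehat X)\widehat\psi=(r_1,r_2)$, so that $\|r_1\|,\|r_2\|\le w$. Then
$$
y=(E-X_\oplus)^{-1}(Vu+r_2),\qquad Mu=r_1+V^*(E-X_\oplus)^{-1}r_2 .
$$
On the event $\Xi\le C$, these give $1\le C\|u\|+Cw$ and $\|Mu\|\le Cw$. Finally, $u=GMu+G\Delta(G)u$ gives $\|\Delta(G)u\|\ge c$ when $w$ is small. ∎

### 3.3 Proofs of outlier locations and semilocalization

Fix a small $w$ and put $E_k=kw$. With probability at least $1-N^{-\nu-1}$, both $X$ and $\widehat X$ have norm less than $2\ell^L-1$. It thus suffices to consider the polylogarithmically many $E_k\in\mathcal U_{\kappa/2}$ with $|E_k|\le2\ell^L$. We apply Lemma 3.1 and Proposition 3.2 at all of them by a union bound, and work on the event $\Xi\le C$.

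*Proof of Theorem 1.2.* Take $w\le w_0\wedge(\epsilon/3)$. Choose a smooth real $f$ supported in $(-1,1)$ with $\sum_kf(x-k)^2=1$, and put $f_k(x)=f(x/w-k)$. Given $J$, let $k$ range over the indices above with $\operatorname{dist}(E_k,J)\le w$, and define
$$
T\psi=\big(\Theta_{E_k}f_k(X)\psi\big)_k,\qquad\widehat T\widehat\psi=\big(\Theta_{E_k}\pi f_k(\widehat X)\widehat\psi\big)_k .
$$
By Proposition 3.2, $\|T\psi\|^2\ge c^2\sum_k\|f_k(X)\psi\|^2=c^2\|\psi\|^2$ on the spectral subspace of $X$ for $J$. Hence $TT^*$ has at least $\mathsf N_X(J)$ eigenvalues of size at least $c^2$, and its rank is at most $\mathsf N_X(J^\epsilon)$. The same holds for $\widehat T\widehat T^*$ with $\mathsf N_M$.

The difference $TT^*-\widehat T\widehat T^*$ is block tridiagonal, with blocks
$$
\Theta_{E_k}\big[(f_kf_l)(X)-\pi(f_kf_l)(\widehat X)\pi^*\big]\Theta_{E_l}^* .
$$
These do not depend on $J$, and by Lemma 3.1 they all have norm at most $c^2/6$. The difference thus has norm at most $c^2/2$, and Weyl's inequality gives both claims. ∎

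*Proof of Theorem 1.3.* Fix $\eta>0$ and put $F(E)=\mathrm i\eta(M(E)+\mathrm i\eta)^{-1}$. Let $E$ be a grid point with $|E-\lambda|\le w/2$. Choose a test function $0\le\varphi\le1$ supported in $[E-w,E+w]$ and equal to one on $[E-w/2,E+w/2]$.

The blocks of $\Theta=\Theta_E(1-F(E))$ are sums of elements of $\mathcal J$. Since $1-F=(M+\mathrm i\eta)^{-1}M$, Lemma 3.1 and Proposition 3.2 give
$$
\|\Theta\psi\|^2\le\|\Theta\varphi(X)\|^2\le\|\Theta\pi\varphi(\widehat X)\|^2+o(1)\le(Cw/\eta)^2 .
$$
Moreover, $\|F(\lambda)-F(E)\|\le Cw/\eta$. Therefore
$$
c\le\|\Theta_E\psi\|\le C\|F(\lambda)\psi\|+\frac{Cw}\eta\le C\|\mathbf 1_{[-\epsilon,\epsilon]}(M(\lambda))\psi\|+\frac{C\eta}\epsilon+\frac{Cw}\eta .
$$
The constants depend only on $L,\kappa,\nu$. Choose $\eta$ small, and then $w$ small. ∎

## 4 Proofs of Transition Theorems

### 4.1 General counting estimates

Fix $E\in\mathcal U_\kappa$, write $M=M(E)$ and $G=G(E)$, and let $\mathsf n(a)$ be the number of eigenvalues of $M$ in $[-a,a]$. The next two lemmas are proved in Appendix B.

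**Lemma 4.1.** For fixed $a,\nu>0$ there is $c>0$ such that, for large $N$ and every unit vector $u$,
$$
\mathbb P(\|Mu\|\le a)\le e^{-\mathcal I_a(E,u)},\qquad\mathbb P(\|Mu\|\le2a)\ge ce^{-\mathcal I_a(E,u)}-N^{-\nu}.
$$

**Lemma 4.2.** Fix $0<a<a'$. For large $N$ there is a random variable $T$ with $\mathsf n(a)\le T\le\mathsf n(a')$ and $\operatorname{Var}T\le\mathbb E\,\mathsf n(a')+1$.

### 4.2 Reduction to an orthonormal basis

**Proposition 4.3.** Fix $\nu>0$ and $0<a\le\kappa/2$, and suppose $|E|\le2\ell^L$. For large $N$,
$$
\mathbb E\,\mathsf n(a)\le\ell^{4L+13}\,\mathcal N_{5a}(E)+N^{-\nu}.
$$

*Proof.* Choose a test function $\mathbf 1_{[-a,a]}\le\chi\le\mathbf 1_{[-2a,2a]}$ and put $\Pi=\chi(M)$. Constants in this proof may depend on $a$. Exceptional events are taken with a failure exponent much larger than $\nu$.

*Step 1: the range of $\Pi$ overlaps individual summands.* Let $\Delta_I=\sum_{i\in I}(Z_iGZ_i-\mathbb EZ_iGZ_i)$. Then $\Delta_I=\mathcal O(1)$, $\mathbb E'\Delta_I=q\Delta(G)$ and $\mathbb E'\Delta_I^2=\mathcal O(q)$. The matrix $r_q^{-1}(M-\widetilde M)$ is small. Expanding $\Pi-\widetilde\Pi$ by (2.2) and the resolvent identity, Lemma 2.2(a) gives
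$$
\mathbb E'[\widetilde\Pi G\Delta_I\widetilde\Pi]=q\,\Pi G\Delta(G)\Pi+\mathcal O(qr_q).
$$

Fix $0<\theta<1$. Call $Z$ *heavy* for a matrix $P$ if $\|ZP\|\vee\|ZGP\|>\theta\ell^{-1/2}$, and *light* otherwise. Given $(I,\widetilde{\mathbf Z})$, the matrix $\widetilde\Pi G\Delta_I\widetilde\Pi$ is the centered sum of the independent matrices $(Z_iG\widetilde\Pi)^*G(Z_i\widetilde\Pi)$, $i\in I$. Split each of them according to whether $Z_i$ is heavy for $\widetilde\Pi$, and center the two parts separately.

The light terms have norm at most $C\theta^2/\ell$, and both variances of their sum are at most $C\theta^2/\ell$. By Lemma C.2 their sum is $\mathcal O(\theta)$. Let $F$ be $q^{-1}\mathbb E'$ of the heavy sum. Each heavy term has trace norm at most $C/\ell$, so
$$
\Pi G\Delta(G)\Pi=F+\mathcal O(r_q+\theta/q),\qquad\mathbb E\|F\|_1\le\frac C\ell\sum_i\mathbb P(Z_i''\text{ is heavy for }\Pi),
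$$
where $\mathbf Z''$ is a further independent copy of $\mathbf Z$.

Choose $q$, and then $\theta$, so that the error has norm at most $1/4$ outside an exceptional event. A unit eigenvector $u$ of $M$ with eigenvalue in $[-a,a]$ satisfies $\Pi u=u$ and $\|u-G\Delta(G)u\|=\|GMu\|\le1/2$. Thus $\operatorname{Re}\langle u,Fu\rangle\ge1/4$, and $\mathsf n(a)\le4\|F\|_1$.

*Step 2: seeds.* For each $i$, take orthonormal eigenvectors $e$ of $Z_i''$ for all eigenvalues of modulus greater than $\frac12\theta\kappa\ell^{-1/2}$. By (1.1), there are boundedly many. Call the vectors $e$ and $Ge$ *seeds*.

If $Z_i''$ is heavy for $\Pi$, its remaining eigenvalues account for at most half of the threshold. So one of its seeds $x$ satisfies $\|\Pi x\|\ge c_1$, for a constant $c_1>0$. Hence
$$
\mathbb E\,\mathsf n(a)\le C\,\mathbb E\,\#\{x:\|\Pi x\|\ge c_1\}+N^{-\nu-1},\qquad\Big\|\sum_xxx^*\Big\|\le C\ell\,\sigma(\mathbf Z'')^2. \tag{4.1}
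$$
There are at most $CN\ell\,\sigma(\mathbf Z'')^2$ seeds. We may therefore discard exceptional events and condition on $\mathbf Z''$ with $\sigma(\mathbf Z'')\le C$.

*Step 3: approximate null vectors determined by a subsample.* Resample again, with a new constant $q$ so small that $\|M-\widetilde M\|\le a$ outside an exceptional event. As in Maurey's empirical method, put
$$
M_I=E-A-q^{-1}\mathcal D_I(G),\qquad y_x=\chi(M_I)x .
$$
On the event $\Xi\le C$ we have $\|M_I-M\|\le C$. For any vector $y$ determined by $\mathbf Z$,
$$
\mathbb E'\|(M_I-M)y\|^2\le q^{-1}\sum_i\|Z_iGZ_iy\|^2\le C\ell^{-1}\|y\|^2 .
$$
By (2.2) and the resolvent identity, it follows that $\mathbb E'\|y_x-\Pi x\|^2\le C/\ell$, and hence $\mathbb E'\|(M_I-M)y_x\|^2\le C/\ell$. Also $\|M_Iy_x\|\le2a\|y_x\|$.

So if $\|\Pi x\|\ge c_1$, then with conditional probability at least $1/2$ we have $\|y_x\|\ge c_1/2$ and $\|My_x\|\le3a\|y_x\|$. Let $\mathcal X=\{x:\|y_x\|\ge c_1/2\}$ and $u_x=y_x/\|y_x\|$. Then
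$$
\mathbb E\,\mathsf n(a)\le C\,\mathbb E\sum_{x\in\mathcal X}\mathbf 1\{\|\widetilde Mu_x\|\le4a\}+CN^{-\nu-1}. \tag{4.2}
$$
The family $(u_x)_{x\in\mathcal X}$ is independent of $\widetilde M$, which has the law of $M$.

*Step 4: paving.* Condition on this family. Since $\chi(M_I)$ is a contraction, (4.1) shows that its Gram matrix $\Gamma$ has norm at most $C\ell\le\ell^2$. Apply Lemma C.4 to $\Gamma-1$ with $\eta=\ell^{-L-3}$. This splits $\mathcal X$ into at most $C\ell^{4L+12}$ classes, each with Gram matrix within $\ell^{-L-1}$ of the identity.

By polar decomposition, each class becomes orthonormal after moving its vectors by at most $\ell^{-L-1}$. Outside an exceptional event $\|\widetilde M\|\le4\ell^L$, so this changes $\|\widetilde Mu_x\|$ by less than $a$. By Lemma 4.1, each class contributes at most $\mathcal N_{5a}(E)$ to the expected sum in (4.2), apart from exceptional events. ∎

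### 4.3 Proofs of the counting theorem and the tail bound

*Proof of Theorem 1.4.* On the event $\Xi\le C$, the ordered eigenvalues of $M(t)$ increase on $[E-\kappa/2,E+\kappa/2]$ with slopes in $[1,C_1]$, where $C_1=C_1(L,\kappa,\nu)$. Theorem 1.2 then gives, with probability at least $1-N^{-\nu-2}$,
$$
\mathsf n(\epsilon/2)\le\mathsf N_X(J)\le\mathsf n(2C_1\epsilon). \tag{4.3}
$$
The upper bound in (i) follows from Proposition 4.3 if $|E|\le2\ell^L$, and from $W=\mathcal O(1)$ otherwise.

If a unit vector satisfies $\|Mu\|\le\epsilon/8$, at least $3/4$ of its spectral mass for $M$ lies in $[-\epsilon/4,\epsilon/4]$. Summing over a basis and using Lemma 4.1,
$$
\mathbb E\,\mathsf n(\epsilon/4)\ge c\,\mathcal N_{\epsilon/16}(E)-N^{-\nu-1}. \tag{4.4}
$$
This gives the lower bound in (i).

For (ii), fix $j_0$ with $(3/2)^{j_0}\cdot3\delta/4>1$. Put $a_j=\frac\epsilon4(1+j/j_0)$ and $m_j=\mathbb E\,\mathsf n(a_j)$. By (4.4), $m_0\ge N^{3\delta/4}$, while $m_{j_0}\le N$. Hence $m_{j+1}\le m_j^{3/2}$ for some $j<j_0$. Lemma 4.2 and Chebyshev's inequality give
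$$
\mathbb P\big(\mathsf n(\epsilon/2)<m_j/2\big)\le8m_j^{-1/2}\le8N^{-3\delta/8}.
$$
Together with (4.3) and (4.4), this proves (ii). ∎

*Proof of Corollary 1.5.* Take $\kappa=\epsilon$ and $\nu=K+1$ in Theorem 1.4, and fix $\epsilon'<\epsilon/(2C)$. Cover $[-2\ell^L,2\ell^L]\setminus(\Sigma\cup\mathcal E_h)^\epsilon$ by at most $\ell^{L+1}$ intervals of radius $\epsilon'$ with centers $E$ in that set.

If $\mathcal I_{C\epsilon'}(E,u)<h$, some tilt of entropy less than $h$ gives $\mathbb E_{\mathbb Q}M(E)$ an eigenvalue in $[-C\epsilon',C\epsilon']$. Since $\mathbb E_{\mathbb Q}M'\succeq1$, this forces $\operatorname{dist}(E,\mathcal E_h)\le C\epsilon'$, a contradiction. Thus $\mathcal N_{C\epsilon'}(E)\le Ne^{-h}$, and a union bound proves the first claim.

If $E\in\mathcal E_h$, then $\mathcal I_0(E,u)\le h$ for some unit $u$. Lemma 4.1 and (4.3) give the second claim. ∎

### 4.4 Proof of the embedding theorem

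*Proof of Theorem 1.6.* Let $u_j^*$ be the rows of $U$, so that $\sum_ju_ju_j^*=1$ and $\|u_j\|\le1$. On $\mathbb C^n\oplus\mathbb C^m$, consider
$$
X=\begin{pmatrix}1&SU\\(SU)^*&-1\end{pmatrix},\qquad Z_{xj}=S_{xj}(e_xu_j^*+u_je_x^*).
$$
The negative eigenvalues of $X$ are exactly $-\sqrt{1+s^2}$, where $s$ runs over all $m$ singular values of $SU$, including zeros. Assumption 1.1 holds uniformly in $U$, because $\|Z_{xj}\|_{\rm HS}^2\le2/d$ and $\sum_{x,j}\mathbb E|\operatorname{tr}Z_{xj}B|^2\le2(mn)^{-1/2}\|B\|_{\rm HS}^2$.

Put $c_1=m\,\mathbb ES_{11}^2\to\vartheta^{-2}$ and $c_2=n\,\mathbb ES_{11}^2\to\vartheta^2$. For scalars $g_1,g_2$ we have $\mathcal S(g_1\oplus g_2)=c_1g_2\oplus c_2g_1$. Let $t=t(z)$ be the solution of
$$
z^2-1=c_1+c_2+c_1c_2t+1/t,\qquad|t|<(c_1c_2)^{-1/2}.
$$
Then $g_1=(1+c_1t)/(z-1)$ and $g_2=t/g_1$ solve (1.2). By uniqueness for large $|z|$, $G=g_1\oplus g_2$. The vacuum state is faithful, so $\Sigma$ is the set of singularities of $\operatorname{tr}G$. Its negative part therefore corresponds to $s\in[\sqrt{c_2}-\sqrt{c_1},\sqrt{c_2}+\sqrt{c_1}]$.

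Define $\beta_x=\sum_jS_{xj}^2\|u_j\|^2$ and $D=\sum_{x,j}S_{xj}^2u_ju_j^*$. A direct computation gives
$$
GM=1-tY,\qquad Y=\operatorname{diag}(\beta_x-c_1)\oplus(D-c_2).
$$
The negative zeros of $M$ are thus given by
$$
E^2-1=c_1+c_2+y+c_1c_2/y,\qquad y\in\operatorname{Spec}Y,\quad|y|>\sqrt{c_1c_2}. \tag{4.5}
$$
The right side tends to $\Lambda(\vartheta^2+y)^2$ and increases on each of its two branches.

By Lemma C.1 with $\rho=1/d$, with probability tending to one, $\operatorname{Spec}D\subset[a_--o(1),a_++o(1)]$. The rate $(c+y)\log(1+y/c)-y$ decreases in $c$, so the same lemma and a union bound give $\max_x\beta_x-c_1\le a_+-\vartheta^2+o(1)$. Since $\beta_x-c_1\ge-c_1>-\sqrt{c_1c_2}$, the $\beta_x$ do not contribute to the lower branch. Theorem 1.2 and (4.5) now give the stated bounds.

For $U=1$, the matrix $D$ is diagonal, and its entries are independent normalized binomial degrees up to $o(1)$. Their extremes converge in probability to $a_\pm$ [9, Section 4]. If $\lambda_\pm$ lies outside the bulk, Theorem 1.2 supplies a singular value near it. If it is a bulk edge, the Marčenko–Pastur law does. ∎

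## Appendix A. Deferred Proofs in Section 2

### A.1 Proof of Lemma 2.1

*A Gaussian bound.* For a deterministic Hermitian family $\mathbf Y$ and independent standard Gaussians $g_k$,
$$
\Big\|\sum_kg_kY_k\Big\|_{(\nu)}\le C_\nu\big(\sigma(\mathbf Y)+\sqrt\ell\,v(\mathbf Y)\big). \tag{A.1}
$$
This bound and the following argument are due to [5]. Let $b=\sum_kY_k\partial_k$ act on $\mathbb C^N$-valued polynomials in Gaussian $L^2$. Multiplication by $\sum_kg_kY_k$ is $b+b^*$, and
$$
\|b^*\Psi\|^2=\sum_k\|Y_k\Psi\|^2+\sum_{k,l}\langle Y_k\partial_l\Psi,Y_l\partial_k\Psi\rangle .
$$
The last sum equals $\mathbb E\sum_{x,y,z}F_{xyz}\overline{F_{xzy}}$, where $F_{xyz}=\sum_k\overline{(Y_k)_{xy}}\,\partial_k\Psi_z$. It is at most $v^2\sum_k\|\partial_k\Psi\|^2\le jv^2\|\Psi\|^2$ when $\Psi$ has degree at most $j$. Hence $\mathbb E\operatorname{tr}(\sum_kg_kY_k)^{2j}\le N(4\sigma^2+4jv^2)^j$. Taking $j=\lceil\nu\ell\rceil$ gives (A.1).

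*Independent copies.* Hermitian dilation changes only constants, so assume the $Y_i$ are Hermitian. Let $\mathbf Y=(Y_{ia})_{i,\,a\le k}$ consist of $k$ independent copies of each $Y_i$. Lemma C.1 applied to the $Y_{ia}^2$ gives $\|\sigma(\mathbf Y)^2\|_{(\nu)}\le e^2ks^2+C_\nu$.

Apply it also to the operators $B\mapsto Y_{ia}\operatorname{tr}(Y_{ia}B)$, in dimension $N^2$, with $\rho=L/\ell$ and $\mu=kN^{-1/L}$. For large $N$ and all $t\ge1$,
$$
\mathbb P\big(v(\mathbf Y)^2\ge tL/\ell\big)\le N^{2-t/(2L)} .
$$
Thus $\|\ell\,v(\mathbf Y)^2\|_{(\nu)}\le C_\nu$. The same two estimates with $k=1$ give $\Xi=\mathcal O(1)$.

*Comparison.* Let $g_{ia}$ be independent standard Gaussians, let $a_i$ maximize $|g_{ia}|$, and let $\varepsilon_i$ be the sign of $g_{ia_i}$. By symmetry,
$$
\mathbb E[g_{ia}\,|\,a_i,\varepsilon_i]=\gamma_k\varepsilon_i\mathbf 1_{a=a_i},\qquad\gamma_k=\mathbb E\max_{a\le k}|g_{1a}|\ge c\sqrt{\log k}.
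$$
Symmetrization and Jensen's inequality give
$$
\Big\|\sum_iY_i\Big\|_{(\nu)}\le2\Big\|\sum_i\varepsilon_iY_{ia_i}\Big\|_{(\nu)}\le\frac2{\gamma_k}\Big\|\sum_{i,a}g_{ia}Y_{ia}\Big\|_{(\nu)} .
$$
Now apply (A.1) conditionally on $\mathbf Y$. ∎

### A.2 Proof of Lemma 2.2

(a) Put $t=e(\mathbb E'\|T\|^\ell)^{1/\ell}$. Then $t=\mathcal O(a)$ by Jensen's inequality, and $\mathbb P(\|T\|>t\,|\,\mathbf Z)\le1/N$. Splitting on this event and using Cauchy–Schwarz,
$$
\|\mathbb E'PTQ\|\le t\,\|\mathbb E'PP^*\|^{1/2}\|\mathbb E'Q^*Q\|^{1/2}+N^{-1/2}\big(\mathbb E'\|P\|^2\|T\|^2\|Q\|^2\big)^{1/2}.
$$

(b) Apply Lemma 2.1 to $\mathbf 1_{i\in I}Z_i$, with $s^2\le qL$ and $k=\lfloor1/q\rfloor$. This gives $W_I=\mathcal O(r_q)$. Also $\mathbb E'W_I^2=q(1-q)\mathcal D(1)+q^2W^2=\mathcal O(q)$.

The same norm bound holds after inserting independent signs $\varepsilon_i$. Hence $\mathcal D_I(1)=\mathbb E_\varepsilon(\sum_{i\in I}\varepsilon_iZ_i)^2=\mathcal O(r_q^2)$.

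Let $P_I$ be the block row $(\mathbf 1_{i\in I}Z_i)_i$. Then $P_I=\mathcal O(r_q)$, $\mathbb E'P_IP_I^*=q\mathcal D(1)$, and $\mathcal D_I(B)=P_I(1\otimes B)P_I^*$. Part (a) gives $\mathbb E'\mathcal D_I(B)\mathcal D_I(B)^*=\mathcal O(qr_q^2)$, and likewise with $B^*$. The primed sums are treated in the same way. ∎

### A.3 Proof of Lemma 2.3

Let $F^{(i)}$ be $F$ with only $Z_i$ replaced by $Z_i'$, and put $\delta_iF=F-F^{(i)}$. By (2.1), $\delta_iF$ is a bounded sum of terms
$$
U\zeta U'\qquad\text{and}\qquad U\zeta T\zeta'U', \tag{A.2}
$$
where $\zeta,\zeta'\in\{Z_i,Z_i'\}$, the words $U,U'$ depend on neither $i$ nor $\mathbf Z'$, and $\|T\|\le C\Xi^C$. In particular,
$$
\sum_i\mathbb E'(\delta_iF\,\delta_iF^*+\delta_iF^*\delta_iF)=\mathcal O(1). \tag{A.3}
$$

(a) We may assume $F$ is Hermitian. For a deterministic Hermitian family $\mathbf Y$, put $\mathcal T(B)=\sum_kY_kBY_k$. We claim that
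$$
\|\mathcal T(F-\mathbb EF)\|_{(\nu)}\le C_\nu\,\sigma(\mathbf Y)v(\mathbf Y). \tag{A.4}
$$
Abbreviate the two parameters by $\sigma,v$. For a unit vector $x$, let $T_x$ have columns $Y_kx$. Then $\|T_x\|_{\rm HS}\le\sigma$ and $\langle y,\mathcal T(B)x\rangle=\operatorname{tr}(T_y^*BT_x)$. For any orthonormal basis, $\sum_yT_y^*T_y$ is the Gram matrix of $\mathbf Y$. It has norm $v^2$, and so $\|T_y\|\le v$.

For the first kind of term in (A.2),
$$
\sum_i\mathbb E'\|\mathcal T(U\zeta U')x\|^2=\sum_y\sum_i\mathbb E'|\operatorname{tr}(\zeta U'T_xT_y^*U)|^2\le\frac{C\Xi^C}\ell\sum_y\|T_xT_y^*\|_{\rm HS}^2\le\frac{C\Xi^C}\ell\sigma^2v^2 .
$$
For the second kind,
$$
\|\mathcal T(U\zeta T\zeta'U')x\|\le v\,\|U\zeta T\zeta'U'T_x\|_1\le C\Xi^C\ell^{-1/2}v\,\|\zeta'U'T_x\|_{\rm HS},
$$
and summing squares gives the same bound. So the variance proxy of $\mathcal T(F)$ has norm at most $C\Xi^C\sigma^2v^2/\ell$. Lemma C.3 with $j=\lceil\nu\ell\rceil$ proves (A.4).

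Taking $\mathbf Y=(A_k)$ proves the claim for $\mathcal S$. For $\mathcal D$, condition on $\mathbf Y=(Z_i)_{i\in I}$, for which $\sigma v\le\Xi\ell^{-1/2}$. Then (A.4) gives $\mathcal D_I(\widetilde F-\mathbb EF)\approx0$. Now
$$
q\,\mathcal D(F-\mathbb EF)=\mathbb E'\mathcal D_I(\widetilde F-\mathbb EF)+\mathbb E'\big[P_I(1\otimes(F-\widetilde F))P_I^*\big].
$$
Since $F-\widetilde F=\mathcal O(r_q)$, the right side is $\mathcal O(qr_q)$ by Lemma 2.2(a). Divide by $q$ and let $q\to0$.

(b) Put $Y_i=Z_iBZ_i-\mathbb EZ_iBZ_i$. Independence gives $\mathbb E[F^{(i)}Y_iF'^{(i)}]=0$, so
$$
\mathbb E[F\Delta(B)F']=\sum_i\mathbb E\big[\delta_iF\,Y_iF'+FY_i\,\delta_iF'-\delta_iF\,Y_i\,\delta_iF'\big].
$$
We have $\|Y_i\|\le C/\ell$ and $\|\sum_i(Y_iY_i^*+Y_i^*Y_i)\|\le C\Xi/\ell$. By Cauchy–Schwarz and (A.3), the sum is $O(\ell^{-1/2})$.

(c) Put $\bar R=\mathbb ER(z)$ and $\delta_i=Z_i-Z_i'$. Then $\mathbb E[WR]=\sum_i\mathbb E[Z_i(R-R^{(i)})]$, where $R-R^{(i)}=R\delta_iR-R\delta_iR^{(i)}\delta_iR$. The cubic terms sum to $O(\ell^{-1/2})$ by Cauchy–Schwarz. By (a) and (b),
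$$
\mathbb E[WR]=\mathbb E[\mathcal D(R)R]+o(1)=\mathcal S(\bar R)\bar R+o(1).
$$
Hence $(z-A-\mathcal S(\bar R))\bar R=1+o(1)$, and (1.2) gives $\bar R-G=G\,\mathcal S(\bar R-G)\bar R+o(1)$. This proves the claim when $|\operatorname{Im}z|^2\ge2L$. Vitali's theorem, applied to $z\mapsto\langle x_N,(\bar R-G)(E_N+z)y_N\rangle$ for arbitrary unit vectors $x_N,y_N$ and real $E_N$, gives the general case. ∎

## Appendix B. Deferred Proofs in Section 4

*Proof of Lemma 4.1.* Condition the law of $\mathbf Z$ on $\{\|Mu\|\le a\}$, and let $\mathbb Q$ be the product of the resulting marginals. Superadditivity of relative entropy gives $H(\mathbb Q)\le-\log\mathbb P(\|Mu\|\le a)$. Since $M$ is additive in the summands, $\|\mathbb E_{\mathbb Q}Mu\|\le a$. This proves the first bound.

For the second, we may assume $\mathcal I_a(E,u)\le\nu\ell$. Take an admissible tilt with $H(\mathbb Q)\le\mathcal I_a(E,u)+1$. The entropy inequality, applied to the variables $\ell\|Z_iu\|^2/L\in[0,1]$, gives
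$$
\frac\ell L\sum_i\mathbb E_{\mathbb Q}\|Z_iu\|^2\le H(\mathbb Q)+(e-1)\ell .
$$
So the variance of $Mu$ under $\mathbb Q$ is at most $\sum_i\mathbb E_{\mathbb Q}\|Z_iGZ_iu\|^2\le C/\ell$. The event $\mathcal B=\{\|Mu\|\le2a\}$ therefore has $\mathbb Q(\mathcal B)\ge1-C/\ell$. By data processing,
$$
-\log\mathbb P(\mathcal B)\le\frac{H(\mathbb Q)+\log2}{\mathbb Q(\mathcal B)}\le\mathcal I_a(E,u)+C. \qquad∎
$$

*Proof of Lemma 4.2.* Put $a_*=(a+a')/2$. Choose a smooth $\mathbf 1_{[-a,a]}\le\phi\le\mathbf 1_{[-a_*,a_*]}$ and let $T=\operatorname{tr}\phi(M)$. With $Y_i=Z_iGZ_i$, the variable $T_i=\operatorname{tr}\phi(M+Y_i)$ does not depend on $Z_i$. Since $\pm Y_i\preceq\kappa^{-1}Z_i^2$,
$$
|T-T_i|\le C\sup_{0\le t\le1}\operatorname{tr}\big[\mathbf 1_{[-a_*,a_*]}(M+tY_i)\,Z_i^2\big].
$$
Let $P=\mathbf 1_{[-a',a']}(M)$. An eigenvector $u$ of $M+tY_i$ with eigenvalue in $[-a_*,a_*]$ satisfies
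$$
\|(1-P)u\|\le C\|Y_iu\|\le C\ell^{-1/2}\|Z_iu\|.
$$
Hence $\|Z_iu\|\le2\|Z_iPu\|$ for large $N$. Summing over orthonormal eigenvectors gives $|T-T_i|\le C\|Z_iP\|_{\rm HS}^2$. By the Efron–Stein inequality,
$$
\operatorname{Var}T\le\sum_i\mathbb E(T-T_i)^2\le C\ell^{-1}\,\mathbb E[\Xi\,\mathsf n(a')]\le\mathbb E\,\mathsf n(a')+1. \qquad∎
$$

## Appendix C. Technical Lemmas

**Lemma C.1 (Matrix Chernoff [18, Theorem 1.1]).** Let $0\preceq P_i\preceq\rho$ be independent $D\times D$ matrices. If $\sum_i\mathbb EP_i\preceq\mu$ and $t\ge\mu$, then
$$
\mathbb P\Big(\lambda_{\max}\Big(\sum_iP_i\Big)\ge t\Big)\le D\exp\Big(-\frac{t\log(t/\mu)-t+\mu}\rho\Big).
$$
If $\sum_i\mathbb EP_i\succeq\mu$ and $0\le t\le\mu$, the same bound holds for $\mathbb P(\lambda_{\min}(\sum_iP_i)\le t)$.

**Lemma C.2 (Matrix Bernstein [18, Theorem 1.6]).** Let $Y_i$ be independent centered $N\times N$ matrices with $\|Y_i\|\le\rho$, and define $s$ as in Lemma 2.1. For $t\ge0$,
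$$
\mathbb P\Big(\Big\|\sum_iY_i\Big\|\ge t\Big)\le2N\exp\Big(-\frac{t^2/2}{s^2+\rho t/3}\Big).
$$

**Lemma C.3 (Matrix Efron–Stein [15, Theorem 4.2]).** Let $F$ be a bounded Hermitian function of $\mathbf Z$, and let $\mathsf V=\frac12\sum_i\mathbb E'(F-F^{(i)})^2$ be its variance proxy. For every integer $j\ge1$,
$$
\mathbb E\operatorname{tr}(F-\mathbb EF)^{2j}\le(4j-2)^j\,\mathbb E\operatorname{tr}\mathsf V^j .
$$

**Lemma C.4 (Paving [13, Theorem 6.1]).** Let $T$ be Hermitian with zero diagonal, and let $0<\eta<1$. The index set can be partitioned into at most $C\eta^{-4}$ classes, with $C$ absolute, such that each corresponding principal submatrix has norm at most $\eta\|T\|$.
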